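# Sharp Multiplier Theorems for Non-Homogeneous Operators on 2-Step Nilpotent Groups

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove a Mihlin–Hörmander theorem for the hypoelliptic operators of Calzi and Ricci on an arbitrary $2$-step nilpotent group. If the group has dimension $d$ and its derived algebra has dimension $\ell$, the regularity threshold is at most $(d+(\ell-4)_+)/2$. For sub-Laplacians it therefore equals $d/2$ when $\ell\le4$, in particular when $d\le8$. We then show that the conjectured value $d/2$ is false in general: it fails for a homogeneous sub-Laplacian with $d=9$ and $\ell=5$. Finally, we compute the threshold of every left-invariant Laplacian on every free $2$-step group, and of every sub-Laplacian on those with at most seven generators.

## 1 Introduction

Let $\mathcal L$ be a positive hypoelliptic left-invariant operator on a simply connected nilpotent Lie group $G$ of dimension $d$. Fix a non-zero $\psi\in C_c^\infty(\mathbb R_+)$ and put
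$$\|F\|_\alpha=\sup_{t>0}\|\psi\,F(t\,\cdot)\|_{B^\alpha_{\infty,\infty}}.$$
The *threshold* $\varsigma(\mathcal L)$ is the infimum of the $\alpha$ such that $\|F(\mathcal L)\|_{p\to p}\le C_p\|F\|_\alpha$ for every $F$ and every $p\in(1,\infty)$. Requiring weak type $(1,1)$, or using $L^2$ Sobolev norms, can only increase it.

For a homogeneous sub-Laplacian on a stratified group of homogeneous dimension $Q$ one has $\varsigma\le Q/2$ [Ch, MaMe]. The value $d/2$ was first obtained on groups of Heisenberg type [He, MS]. It was then proved for other classes (cf., for instance, [M1, M2]), including all $2$-step groups with $d\le7$ or with second layer of dimension at most $2$ [MM1]. In step $2$ one always has $d/2\le\varsigma<Q/2$ [MM2], and $\varsigma\ge d/2$ for every sub-Laplacian [MMN]. Equality has been conjectured in general. The recent paper [HY] proves it on the Engel group and records it as open even in step $2$.

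Non-homogeneous sub-Laplacians were studied in [A, S]. Calzi and Ricci [CR] treat the images of positive Rockland operators on quotients of a graded group $\widetilde G$. Let $\ell=\dim[\mathfrak g,\mathfrak g]$. When $\widetilde G$ is stratified of step $2$, their Theorem 5.17 gives $\varsigma\le(d+\ell-h)/2$, where $h$ is a capacity in the sense of [M1]. On the free $2$-step groups $N_{n,2}$ with $n\ge3$ generators, $h=0$.

Our results fall into two parts. In the first (Sections 3 and 4) we assume only that $G$ has step $2$. If $n$ is the codimension of its centre, every operator in the class of [CR] satisfies
$$\varsigma(\mathcal L)\le\varrho:=\tfrac12\big(d+\min\{(\ell-4)_+,\kappa_n\}\big),\qquad \kappa_n:=\max_{q\in\mathbb N,\ 2q\le n}2q(n-2q-1),\tag{1.1}$$
uniformly along the family joining $\mathcal L$ to its contractions (Theorem 4.3). On stratified groups this gives $\varsigma\le\frac12\max(d,Q-4)$.

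In the second part (Section 5) we show that both terms of the minimum are attained (Theorem 5.2):

| Group and operator | $d/2$ | $\varsigma$ | $Q/2$ |
|---|---|---|---|
| a $9$-dimensional group, homogeneous sub-Laplacian | $9/2$ | $5$ | $7$ |
| $N_{4,2}$, any sub-Laplacian | $5$ | $6$ | $8$ |
| $N_{n,2}$, $4\le n\le7$, any sub-Laplacian | $n(n+1)/4$ | $d/2+n-3$ | $n^2/2$ |
| $N_{n,2}$, $n\ge4$, any elliptic sub-Laplacian | $n(n+1)/4$ | $(d+\kappa_n)/2$ | $n^2/2$ |

Thus the conjecture is false, and $9$ is the least dimension of a $2$-step counterexample. The reason is that $N_{n,2}$ has many quotients of the form $N_{a,2}\times N_{n-a,2}$, and each of them accounts for the mass of a Schrödinger kernel on a separate region of the group.

We do not determine the threshold on every $2$-step group. For Métivier groups with $\ell>4$, for instance, the bound of [CR] can be smaller than (1.1). For non-elliptic sub-Laplacians on $N_{n,2}$ with $n\ge8$ we obtain $\varsigma=3n^2/8+O(n)$, with upper and lower bounds differing by less than $n/8$.

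We use the functional calculus of Dixmier [D]. Decompositions of the central frequency go back to [M2, MM1], although ours does not differentiate spectral projections. Stationary phase for Schrödinger kernels is the method of [MM2], and Lemma 6.2 rests on the operator convexity of $-s\cot s$ found by Li [L].

## 2 General Setting

### 2.1 Contractions

Let $\widetilde{\mathcal L}$ be a positive Rockland operator of degree $\delta$ on a graded group $\widetilde G$. Let $\mathcal L$ be its image on $G=\widetilde G/\exp\mathfrak i$, where $\mathfrak i$ is an ideal. Every *sub-Laplacian* $-\sum Y_j^2$, with $(Y_j)$ generating $\mathfrak g$, arises in this way.

Dilating $\mathfrak i$ gives groups $G_s\cong G$ and operators $\mathcal L_s$ for $0<s<\infty$, with $\mathcal L_1=\mathcal L$, and two contractions for $s=0,\infty$. We need the following facts from [CR, Sections 2 and 5].

- **(a)** For $s\in[0,1]$, the $G_s$ can be realized in exponential coordinates on one Euclidean space. The bracket is continuous in $s$, and the kernels of $e^{-\mathcal L_s}$ are bounded in the Schwartz space $\mathcal S$. The same holds for $s\in[1,\infty]$.
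- **(b)** $G_s$ has a subadditive modulus $|\cdot|_s\lesssim1+|\cdot|$ with uniformly doubling balls. Dilation by $r$ is an isomorphism $G_s\to G_{s/r}$ which multiplies the modulus by $r$ and carries $\mathcal L_s$ to $r^\delta\mathcal L_{s/r}$.

Assume that $G$ has step $2$, and put $m=d-n$. The Lie algebra of each $G_s$ has an $m$-dimensional central subspace containing the derived algebra (for $s=0,\infty$, take a limit of centres). In orthonormal coordinates, $G_s$ is therefore $\mathbb R^n\times\mathbb R^m$ with
$$(x,u)(x',u')=(x+x',u+u'+\tfrac12[x,x']),\qquad\langle\mu,[x,x']\rangle=\langle J_\mu x,x'\rangle .$$
Here $J:\mathbb R^m\to\mathfrak{so}(n)$ is linear, has rank at most $\ell$, and is bounded uniformly in $s$.

From now on we fix such a $J$ and a function $h=h^*\in\mathcal S$. Constants depend on $J$ and $h$ only through bounds for $\|J\|$ and for the Schwartz seminorms of $h$.

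### 2.2 Twisted Convolution

Write $\hat f(x,\mu)=\int f(x,u)e^{-i\langle\mu,u\rangle}du$. At frequency $\mu$, convolution becomes $\times_{J_\mu}$, where
$$(\phi\times_Mf)(x)=\int\phi(y)f(x-y)e^{-\frac i2\langle My,x\rangle}dy .$$
The operator $T_\mu\phi=\phi\times_{J_\mu}\hat h(\cdot,\mu)$ is bounded and self-adjoint on $L^2(\mathbb R^n)$. For bounded $\Phi$, define $K_\Phi$ by
$$\hat K_\Phi(\cdot,\mu)=T_\mu\Phi(T_\mu)\hat h(\cdot,\mu),\qquad\text{so that}\qquad\|\hat K_\Phi(\cdot,\mu)\|_2\lesssim\|\Phi\|_\infty.\tag{2.1}$$
If $h$ is the kernel of $e^{-\mathcal L}$, then $K_\Phi$ is the kernel of $e^{-2\mathcal L}\Phi(e^{-\mathcal L})$.

### 2.3 Boxes

Let $R\ge2$, and let $\mu$ range in a fixed ball. We write $A\lessapprox B$ for $A\lesssim(\log R)^CB$. Two symmetric convex sets are *comparable* if each lies in a bounded multiple of the other. Matrices carry the Hilbert–Schmidt norm.

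**Definition 2.1.** For a skew-symmetric matrix $M$, set
$$\mathcal B(M)=\{A^TM+MA+R^{-1}N:\ \|A\|,\|N\|\le1,\ N^T=-N\}.$$
Define
$$B(\mu)=\{\nu:|\nu|\le1,\ J_\nu\in\mathcal B(J_\mu)\},\qquad\Xi(\mu)=\{x:|x|<R,\ |J_\mu x|<1\}.$$
Let $\Omega(\mu)=\Xi(\mu)\times R\,B(\mu)^\circ$, where $B^\circ$ is the open polar set, and let $\Omega(E)=\bigcup_{\mu\in E}\Omega(\mu)$.

Let $P_\mu=(J_\mu^TJ_\mu+R^{-2})^{1/2}$, with eigenvalues $p_1\ge\dots\ge p_n\ge1/R$. Then $p_{2j-1}=p_{2j}$, and $p_n=1/R$ if $n$ is odd. In an orthonormal eigenbasis of $P_\mu$, define the quadratic forms
$$\gamma_\mu(\nu)=|\nu|^2+\|J_\nu P_\mu^{-1}\|^2,\qquad\Gamma_\mu(\nu)=|\nu|^2+\sum_{j,k}\frac{(J_\nu)_{jk}^2}{p_j^2+p_k^2}.$$

**Lemma 2.2.** *The following hold:*

1. *$B(\mu)$ is comparable with $\{\Gamma_\mu\le1\}$, and $\Xi(\mu)$ with $\{|P_\mu x|\le1\}$;*
2. *$|\cdot|^2\le\Gamma_\mu\le\gamma_\mu\lesssim R^2|\cdot|^2$, and $\det\gamma_\mu\lesssim\det\Gamma_\mu\prod_{j<k}(p_j/p_k)^2$;*
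3. *if $\gamma_\mu(\nu)\le1/4$, then the forms $P^2$, $\gamma$, $\Gamma$ at $\mu+\nu$ are equivalent to those at $\mu$.*

*Proof.* **1.** Write $M=J_\mu$ and $P=P_\mu$. If $\Gamma_\mu(\nu)\le1$, the skew-symmetric solution $S$ of $P^2S+SP^2=J_\nu$ satisfies $\|PS\|\le1$. Then $J_\nu=A^TM+MA+N/R$ with $A=-MS$ and $N=2S/R$. Conversely, the $(j,k)$ entry of an element of $\mathcal B(M)$ is $O(p_j+p_k)$. The assertion on $\Xi$ is clear.

**2.** The first inequalities are clear. Both forms are restrictions, to the graph of $J$, of diagonal forms on $\mathbb R^m\oplus\mathfrak{so}(n)$. The ratios of their coefficients are $1$ on $\mathbb R^m$, and lie in $[1,2(p_j/p_k)^2]$ for the entry $(j,k)$, $j<k$. The min–max principle gives the bound on the determinants.

**3.** We have $|J_\nu x|\le\frac12|P_\mu x|$, whence $|P_{\mu+\nu}x|\asymp|P_\mu x|$. Now use the monotonicity in $P^2$ of $(I\otimes P^2)^{-1}$ and of $(P^2\otimes I+I\otimes P^2)^{-1}$. ∎

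In particular,
$$|\Omega(\mu)|\asymp R^m|B(\mu)|^{-1}\textstyle\prod_jp_j^{-1},\qquad R^{-m}\lesssim|B(\mu)|\lesssim1,$$
and $\Omega(\mu)$ lies in a ball of radius $O(R^2)$. Lemma 6.1 shows that
$$|E|\lessapprox\mathsf b\quad\text{whenever }|B(\mu)|\asymp\mathsf b\text{ on }E.\tag{2.2}$$

By assertion 3, the metric $\gamma$ is slowly varying. Hence [Hö, Theorem 1.4.10] provides a partition of unity $(\chi_i)$ subordinate to balls $U_i=\{\mu:\gamma_{\mu_i}(\mu-\mu_i)<c\}$ with bounded overlap, where $c\le1/16$, such that $|\partial_\nu^k\chi_i|\lesssim\gamma_{\mu_i}(\nu)^{k/2}$.

## 3 Estimates of the Kernels

The next lemma says that, at frequency $\mu$ and up to time $R$, kernels stay in $\Omega(\mu)$.

**Lemma 3.1.** *For every $k\in\mathbb N$ and every $\nu\in B(\mu)$,*
$$\big\|(|x|/R+|J_\mu x|)^k\hat K_\Phi(\cdot,\mu)\big\|_2+R^{-k}\big\|\partial_\nu^k\hat K_\Phi(\cdot,\mu)\big\|_2\lesssim_k\int|\hat\Phi(\tau)|\,(1+|\tau|/R)^{2k}d\tau .$$

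*Proof.* **1.** By Fourier inversion we may take $\Phi(y)=e^{i\tau y}$ and prove the bound $(1+|\tau|/R)^{2k}$. If $|\tau|>R$, then $R\nu/|\tau|$ belongs to the set $B(\mu)$ defined with $|\tau|$ in place of $R$. So it suffices to consider $|\tau|\le R$.

**2.** Write $M=J_\mu$ and $J_\nu=A^TM+MA+N/R$. For $|\sigma|\le1$ put
$$g=I+\frac{\sigma A}R,\qquad M_\sigma=M+R^{-2}(g^{-1})^T(\sigma N-\sigma^2A^TMA)g^{-1},$$
so that $J_{\mu+\sigma\nu/R}=g^TM_\sigma g$. Define
$$f_\sigma=(\det g)^{-1}\hat h(g^{-1}\cdot,\mu+\sigma\nu/R),\qquad T^\sigma\phi=\phi\times_{M_\sigma}f_\sigma.$$
The map $f\mapsto(\det g)f\circ g$ carries $\times_{M_\sigma}$ to $\times_{g^TM_\sigma g}$. Hence
$$\hat K_\Phi(x,\mu+\sigma\nu/R)=(\det g)\,K^\sigma(gx),\qquad K^\sigma:=T^\sigma e^{i\tau T^\sigma}f_\sigma.\tag{3.1}$$
For $j\ge1$ we have $\partial_\sigma^jM_\sigma=O(R^{-2})$, and $\partial_\sigma^jf_\sigma=O(R^{-1})$ in $\mathcal S$.

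**3.** Let $w=\langle x/R\rangle^k$, and let $L^2_k$ be the space with norm $\|w\phi\|_2$. Since $|w(x)/w(y)-1|\lesssim R^{-1}\langle x-y\rangle^k$, Schur's test gives $\|wT^\sigma w^{-1}-T^\sigma\|_{2\to2}\lesssim1/R$. As $T^\sigma$ is self-adjoint and $|\tau|\le R$, the operators $e^{i\tau T^\sigma}$ are uniformly bounded on $L^2_k$.

Next, $\langle M_\sigma y,x\rangle=\langle M_\sigma y,x-y\rangle$. Hence, for $j\ge1$, the integral kernel of $\partial_\sigma^jT^\sigma$ is $O(R^{-1}\langle y/R\rangle^j\langle x-y\rangle^{-L})$ for every $L$. Thus $\partial_\sigma^jT^\sigma:L^2_{k+j}\to L^2_k$ has norm $O(1/R)$. In the iterated Duhamel formula, each such factor comes with one integration over an interval of length at most $R$. Therefore $\partial_\sigma^je^{i\tau T^\sigma}:L^2_{k+j}\to L^2_k$ has norm $O(1)$.

**4.** The operators $\partial_x+\frac i2M_\sigma x$ act on the right factor of a twisted convolution, and the operators $\partial_x-\frac i2M_\sigma x$ act on the left one. So any product of components of $\partial_x$ and $M_\sigma x$, applied to $K^\sigma$, is a linear combination of terms $(e^{i\tau T^\sigma}f'_\sigma)\times_{M_\sigma}f''_\sigma$. Here $f'_\sigma$, $f''_\sigma$ and their $\sigma$-derivatives are bounded in $\mathcal S$.

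By **3**, all $\sigma$-derivatives of these terms are bounded in every $L^2_k$. At $\sigma=0$ this gives the first estimate. For the second, differentiate (3.1) $k$ times at $\sigma=0$. A derivative falling on the argument $gx$ produces $\langle Ax/R,\partial_x\rangle$, which is controlled by the bounds just proved. ∎

Fix $\chi\in C_c^\infty(\mathbb R^m)$, and a ball $D$ containing the $1$-neighbourhood of its support.

**Proposition 3.2.** *Assume that $D$ is covered by $\lessapprox1$ measurable sets $E$, each satisfying $|E|\,|\Omega(E)|\lessapprox R^{2\varrho}$. If $\hat\Phi$ is supported in $[-R,R]$, then for every $\varepsilon\in(0,1)$ and every $L$,*
$$\int|\chi(D_u)K_\Phi|\,\langle(x,u)\rangle^\varepsilon\,dx\,du\lesssim_{\varepsilon,L}R^{\varrho+(d+3)\varepsilon}\|\Phi\|_\infty+R^{-L}\|\hat\Phi\|_1 .$$

*Proof.* Put $K_i=(\chi\chi_i)(D_u)K_\Phi$. Only $O(R^m)$ of these are non-zero, and the corresponding $U_i$ lie in $D$.

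Let $\rho_i$ be the norm with unit ball $\Omega(\mu_i)$. Apply Lemma 3.1 along a $\Gamma_{\mu_i}$-orthonormal basis, noting that each derivative of $\chi\chi_i$ along these vectors costs $O(R)$. By Plancherel's formula, $\|\rho_i^kK_i\|_2\lesssim_k\|\hat\Phi\|_1$ for every $k$. By the Cauchy–Schwarz inequality, the parts of the $K_i$ outside $R^\varepsilon\Omega(\mu_i)$ contribute $O(R^{-L}\|\hat\Phi\|_1)$ in total.

Assign each $i$ to a set $E$ of the cover such that $|U_i|\lessapprox|U_i\cap E|$, and let $K_E$ be the sum of the $K_i$ assigned to $E$. By (2.1) and bounded overlap,
$$\|K_E\|_2^2\lesssim\|\Phi\|_\infty^2\sum_i|U_i|\lessapprox\|\Phi\|_\infty^2|E|.\tag{3.2}$$
By Lemma 2.2, the corresponding sets $R^\varepsilon\Omega(\mu_i)$ lie in $CR^\varepsilon\Omega(E)$. This set has measure $O(R^{d\varepsilon}|\Omega(E)|)$ and lies in a ball of radius $O(R^3)$. Apply the Cauchy–Schwarz inequality on it and sum over $E$. ∎

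## 4 Multiplier Theorems

We construct two covers of $D$, one for each term of the minimum in (1.1).

**Proposition 4.1.** *$D$ is covered by $\lessapprox1$ sets $E$ with $|E|\,|\Omega(E)|\lessapprox R^{d+\kappa_n}$.*

*Proof.* Split $D$ dyadically, so that on each $E$ the $p_j$ are constant up to a factor $2$ and $|B(\mu)|\asymp\mathsf b$. The same holds, up to constants, on the balls $U_i$ meeting $E$. Their union has measure $\lessapprox\mathsf b$ by (2.2), and each has measure $\gtrsim\mathsf b\prod_{j<k}p_k/p_j$ by Lemma 2.2. So there are $\lessapprox\prod_{j<k}p_j/p_k$ of them, and
$$|E|\,|\Omega(E)|\lessapprox R^m\prod_{j<k}\frac{p_j}{p_k}\prod_jp_j^{-1}=R^m\prod_jp_j^{\,n-2j}.$$
Up to bounded errors, the vector $(-\log_Rp_j)_j$ lies in the simplex whose vertices have $2q$ zeros followed by $n-2q$ ones. At such a vertex the last product is $R^{(n-2q)(2q+1)}=R^{n+2q(n-2q-1)}$. ∎

**Proposition 4.2.** *$D$ is covered by $\lessapprox1$ sets $E$ with $|E|\,|\Omega(E)|\lessapprox R^{d+(\ell-4)_+}$.*

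*Proof.* Since $\kappa_n=0$ for $n\le3$, we may assume $n\ge4$.

**1.** On the set $E$ where $\|J_\mu\|\le1/R$, all the $\Omega(\mu)$ are comparable, and (2.2) gives $|E|\,|\Omega(E)|\lessapprox R^d$. Split the rest of $D$ into $\lessapprox1$ sets $E$ on which, after a permutation of the coordinates $x_j$,
$$\|J_\mu\|\asymp|a(\mu)|\asymp\beta,\qquad p_3\asymp p,\qquad\text{where }a(\mu):=(J_\mu)_{12}.$$
Here $\beta$ and $p$ are constants with $1/R\le p\lesssim\beta\lesssim1$.

Fix such an $E$ of positive measure. Choose $v_1,\dots,v_m\in\overline E$ with maximal $|\det|$, and declare this basis orthonormal. By Cramer's rule $E\subseteq[-1,1]^m$, and now $\|J_\nu\|\lesssim\beta|\nu|$. The new norm dominates a multiple of the old one, so the old sets $\Omega(\mu)$ lie in bounded multiples of the new ones. The product $|E|\,|\Omega(E)|$ is invariant under dual linear changes of $\mu$ and $u$. We may therefore work in the new coordinates.

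**2.** Let $\mathsf j=\begin{pmatrix}0&1\\-1&0\end{pmatrix}$, and take the Schur complement:
$$J_\mu=\begin{pmatrix}a\mathsf j&Y\\-Y^T&Y'\end{pmatrix}=\Lambda^T(a\mathsf j\oplus Z)\Lambda,\qquad\Lambda=\begin{pmatrix}I&(a\mathsf j)^{-1}Y\\0&I\end{pmatrix}.$$
Where $|\mu|\lesssim1$ and $|a(\mu)|\asymp\beta$, the matrices $\Lambda$, $\Lambda^{-1}$ and the differential $d\Lambda$ are bounded. Comparing singular values, we get $\|Z\|+1/R\asymp p$ on $E$.

The function $\Pi=aZ=aY'-Y^T\mathsf jY$ is a matrix-valued quadratic form $\sum\Pi_{ij}\mu_i\mu_j$, and $\|\Pi_{ii}\|=\|\Pi(v_i)\|\lesssim\beta p$. Put
$$\lambda=p+\beta^{-1}\max_{i,j}\|\Pi_{ij}\|,$$
so that $p\le\lambda\lesssim\beta$. We claim that, for every fixed $C$,
$$\big|\{\mu:|\mu|\le C,\ \|\Pi(\mu)\|\le C\beta p\}\big|\lessapprox p/\lambda.\tag{4.1}$$
This is trivial if $\lambda\lesssim p$. Otherwise, for some $i\ne j$, some entry of $\Pi$ equals
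$$c\mu_i\mu_j+c_1\mu_i+c_2\mu_j+c_3+O(\beta p),$$
where $|c|\asymp\beta\lambda$ and $c_1,c_2,c_3$ depend only on the other variables. For fixed $\mu_j$, the admissible $\mu_i$ form a set of measure $\lesssim\min(1,\beta p/|c\mu_j+c_1|)$. Integration in $\mu_j$ gives (4.1).

**3.** Split $E$ further, so that $|B(\mu)|\asymp\mathsf b$ on it. Let $\mathcal H$ be the affine hyperplane $\{a=\beta\}$ of $(\ker J)^\perp$. It has dimension at most $\ell-1$, and its distance from $0$ is $\gtrsim1$.

Project $E$ orthogonally onto $(\ker J)^\perp$ and then radially onto $\mathcal H$. This gives a bounded set $E^\flat$. It multiplies each $J_\mu$ by a scalar of modulus $\asymp1$, and so replaces $\Omega(\mu)$ by a comparable set.

Let $\sigma=1/(\lambda R)\le1$, and let $\mathcal N$ be a maximal $\sigma$-separated subset of $E^\flat$. On the $\sigma$-neighbourhood of $\mathcal N$ we have $\|\Pi\|\lesssim\beta p+\beta\lambda\sigma\lesssim\beta p$. This bound persists under dilations by factors in $[1,2]$ and translations along $\ker J$. Hence (4.1) gives
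$$\#\mathcal N\lessapprox(\lambda R)^{\ell-1}p/\lambda.\tag{4.2}$$

**4.** Take $\mu\in E^\flat$ and $\mu'\in\mathcal N$ with $|\mu-\mu'|\le\sigma$. Since $Z=\Pi/a$,
$$\|Z(\mu)-Z(\mu')\|+\|dZ_\mu-dZ_{\mu'}\|\lesssim\lambda\sigma=1/R.\tag{4.3}$$
Differentiating the factorization in **2** along a vector $\nu$ with $|\nu|\le1$, we obtain
$$J_\nu=A^TJ_\mu+J_\mu A+\Lambda^T\big(a(\nu)\mathsf j\oplus dZ_\mu(\nu)\big)\Lambda,\qquad A=\Lambda^{-1}d\Lambda(\nu).$$
The sets $\mathcal B(J_\mu)$ and $\Lambda^T\mathcal B(a\mathsf j\oplus Z)\Lambda$ are comparable, and $|a(\nu)|\lesssim|a(\mu)|$. It follows that $B(\mu)$ is comparable with
$$\{\nu:|\nu|\le1,\ dZ_\mu(\nu)\in\mathcal B(Z(\mu))\}.$$
By (4.3), $B(\mu)$ and $B(\mu')$ are then comparable.

Now take $x=(x',x'')\in\Xi(\mu)$, with $x'\in\mathbb R^2$. Then $|Z(\mu)x''|\lesssim1$, hence $|Z(\mu')x''|\lesssim1$. Moreover $|J_{\mu'}x|\lesssim1+\beta\sigma R\lesssim\beta/\lambda$, hence $|(\Lambda(\mu')x)'|\lesssim1/\lambda$. The largest singular value of the skew-symmetric matrix $Z(\mu')$ is at least double. So these two conditions and $|x|<R$ confine $x$ to a set which depends only on $\mu'$ and has measure $\lesssim\lambda^{-2}p^{-2}R^{n-4}$.

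Together with (2.2) and (4.2), this yields
$$|E|\,|\Omega(E)|\lessapprox\mathsf b\cdot(\lambda R)^{\ell-1}\frac p\lambda\cdot\frac{R^{n-4}}{\lambda^2p^2}\cdot\frac{R^m}{\mathsf b}=R^d\,\frac{(\lambda R)^{\ell-4}}{pR}.$$
Since $1\le pR\le\lambda R\lesssim R$, the assertion follows. ∎

**Theorem 4.3.** *Assume that $G$ has step $2$, define $\varrho$ by (1.1), and take $\alpha>\varrho$. Then, for every $p\in(1,\infty)$, there is a constant $C$ such that*
$$\|F(\mathcal L_s)\|_{L^1\to L^{1,\infty}}+\|F(\mathcal L_s)\|_{L^p\to L^p}\le C\|F\|_\alpha$$
*for every $F$ and every $s\in[0,\infty]$. If $G$ is stratified and $\mathcal L$ is homogeneous, the estimate for $\mathcal L$ also holds with $H^\alpha$ in place of $B^\alpha_{\infty,\infty}$.*

*Proof.* **1.** Let $F$ be supported in a fixed compact subset of $\mathbb R_+$, and let $h$ be the kernel of $e^{-\mathcal L_s}$. The kernel of $F(\mathcal L_s)$ is $K_\Phi$, where $\Phi(y)=y^{-2}F(-\log y)$ is supported in a fixed compact subset of $(0,1)$. Since $\|T_\mu\|\le\|\hat h(\cdot,\mu)\|_1\lesssim\langle\mu\rangle^{-1}$, we have $K_\Phi=\chi(D_u)K_\Phi$ for a fixed $\chi$.

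Take a Littlewood–Paley decomposition $\Phi=\sum_{j\ge1}\Phi_j$, with $\hat\Phi_j$ supported in $[-2^j,2^j]$. Then $\|\Phi_j\|_\infty\lesssim2^{-j\alpha}\|F\|_{B^\alpha_{\infty,\infty}}$ and $\|\hat\Phi_j\|_1\lesssim2^j\|\Phi\|_2$. Propositions 3.2, 4.1 and 4.2, with $R=2^j$, give for small $\varepsilon>0$
$$\int|K_\Phi|\,\langle(x,u)\rangle^\varepsilon\,dx\,du\lesssim\|F\|_{B^\alpha_{\infty,\infty}},$$
uniformly in $s$.

**2.** We can write $K_\Phi=h*K'*h$, where $K'$ is the kernel associated with $e^{2\lambda}F(\lambda)$. Hence the same bound holds for the left- and right-invariant derivatives of $K_\Phi$.

By (b), the dyadic pieces of a general multiplier have kernels which are dilates of such kernels on the groups $G_{2^{-j}s}$. The weighted bound and the bound on the derivatives then give Hörmander's integral condition uniformly in $s$, by the computation in step 1 of the proof of [CR, Theorem 5.15]. Calderón–Zygmund theory and duality prove the first assertion.

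**3.** In the homogeneous case, choose coordinates adapted to the stratification, so that the dual dilations satisfy $J_{r\cdot\mu}=r^2J_\mu$. For $\mu\in U_i$ we have $\gamma_{\mu_i}(r\cdot\mu-\mu)\lesssim|r-1|^2$. So $r\cdot U_i$ lies in the double of $U_i$ when $|r-1|\le c'$, for a small $c'>0$.

If $\Phi$ is supported in a fixed compact subset of $(0,1)$, homogeneity and the spectral theorem for $T_\mu$ give
$$\int_{|r-1|\le c'}\|\hat K_\Phi(\cdot,r\cdot\mu)\|_2^2\,dr\lesssim\|\Phi\|_2^2 .$$
Averaging in $r$, we get $\|K_i\|_2^2\lesssim|U_i|\,\|\Phi\|_2^2$, so (3.2) holds with $\|\Phi\|_2$ in place of $\|\Phi\|_\infty$. Each $\Phi_j$ has such a support, up to an error which is uniformly $O(2^{-jL}\|\Phi\|_2)$ for every $L$. The preceding steps therefore apply with $H^\alpha$. ∎

Every sub-Laplacian satisfies $\varsigma\ge d/2$ by [MMN, Theorem 1.1]. Moreover, $\ell\ge5$ requires at least four generators, and hence $d\ge9$. We thus obtain the following result.

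**Corollary 4.4.** *Every sub-Laplacian on a $2$-step group with $\ell\le4$, in particular with $d\le8$, has threshold $d/2$.*

## 5 Lower Bounds

Let $V$ be a subspace of $\mathfrak{so}(n)$, with scalar product $\frac12\operatorname{tr}(\mu^T\nu)$. Let $G_V=\mathbb R^n\times V$ be the group defined by $J_\mu=\mu$. Thus $G_V=N_{n,2}$ when $V=\mathfrak{so}(n)$. Consider
$$\mathcal L=-\sum_{j=1}^nX_j^2+\omega(D_u),$$
where the $X_j$ are the standard generators and $\omega\ge0$ is a quadratic form on $V$.

Denote the eigenvalues of $\mu$ by $\pm ib_j(\mu)$, with $b_1\ge b_2\ge\dots\ge0$, together with $0$ if $n$ is odd. By Mehler's formula (cf. [MM2, Section 2]), the kernel $h_z$ of $e^{-z\mathcal L}$, $\operatorname{Re}z>0$, satisfies
$$\hat h_z(x,\mu)=(4\pi z)^{-n/2}\prod_j\frac{zb_j}{\sinh zb_j}\,\exp\Big(-\tfrac14\langle i\mu\coth(iz\mu)x,x\rangle-z\omega(\mu)\Big).\tag{5.1}$$

**Proposition 5.1.** *Let $n=a+2q$, with $a\ge2$ and $q\ge1$. Let $\mathcal W$ be a compact submanifold of the Grassmannian of $a$-planes in $\mathbb R^n$, such that $\mathfrak{so}(W)\oplus\mathfrak{so}(W^\perp)\subseteq V$ for every $W\in\mathcal W$. Then*
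$$\varsigma(\mathcal L)\ge\dim\mathcal W+\frac12\binom{a+1}2+\frac12\binom{2q}2-\frac{q-1}2 .$$
*If $\omega$ is positive definite, the last term may be omitted.*

*Proof.* Take $\alpha>\varsigma(\mathcal L)$, a small $\varepsilon>0$, and a large integer $R$. We call *negligible* a quantity which is $O(R^{-L})$ for every $L$.

**1.** Let $\mathcal P(\lambda)=\sum_t\epsilon_te^{-it\lambda}$, where $t$ runs through a set of integers in $[R,2R]$ and $\epsilon_t=\pm1$. Bernstein's inequality gives $\|e^{-\lambda/2}\mathcal P\|_\alpha\lesssim R^\alpha\|\mathcal P\|_\infty$. Apply the corresponding operator to $h_{1/2}\in L^p$, with $p$ close to $1$. By Hölder's inequality,
$$\int_{|(x,u)|\le CR^2}\Big|\sum_t\epsilon_th_{1+it}\Big|\lesssim R^{\alpha+\varepsilon}\|\mathcal P\|_\infty.\tag{5.2}$$
By dilation, this holds uniformly when $\omega$ is replaced by $s^{-2}\omega$, $s\ge1$. Letting $s\to\infty$, we see that it also holds for $\omega=0$. It therefore suffices to deduce the bounds from (5.2) in two cases:

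- $\omega$ is positive definite, and we put $r=\binom{2q}2$;
- $\omega=0$, and we put $r=\binom{2q}2-q$.

**2.** Fix $W\in\mathcal W$, $t\in[R,2R]$ and $z=1+it$. Identify $W$ and $W^\perp$ isometrically with $\mathbb R^a$ and $\mathbb R^{2q}$. The estimates below are uniform in $W$, since in these coordinates $\omega$ ranges in a compact set. Write
$$x=(x',x'')\in W\oplus W^\perp,\qquad u=(u',u'',u''')\in\mathfrak{so}(W)\oplus\mathfrak{so}(W^\perp)\oplus V_W,$$
where the orthogonal complement $V_W$ consists of off-diagonal block matrices.

Let $S(\xi,\eta)=\frac14\langle i\eta\cot(i\eta)\xi,\xi\rangle$ for $\xi\in W$ and $\eta\in\mathfrak{so}(W)$ with $b_1(\eta)<\pi$. Take $\mu''\in\mathfrak{so}(W^\perp)$. At $\mu=\eta/t+\mu''$, the Gaussian in (5.1) splits into factors depending on $x'$ and on $x''$. Integrating in $x''$ and expanding in $1/t$, we find
$$\int\hat h_z\big((t\xi,x''),\eta/t+\mu''\big)dx''=t^{-a/2}e^{it(S(\xi,\eta)-\omega(\mu''))}\,\frac{\mathcal A(\xi,\eta,\mu'')+O(1/t)}{\prod_{j=1}^q\cosh(zb_j(\mu''))}\tag{5.3}$$
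locally uniformly, with $\mathcal A$ continuous and nowhere zero.

Take $\xi_0,\eta_0,v_0$ as in Lemma 6.2, and $\mu_0''$ with $b_1>\dots>b_q>0$. Let $\chi_1,\chi_2,\chi_3\ge0$ be bump functions with small supports around $\xi_0,\eta_0,\mu_0''$. Put $c_j=2(q-j)+1$ and $\Sigma=\sum c_jb_j+\omega$, and define
$$\phi(x,u)=\chi_1(x'/t)\int\chi_2(\eta)e^{it(S(x'/t,\eta)+\langle\eta,u'/t^2\rangle)}d\eta\int\chi_3(\mu'')e^{i\langle\mu'',u''\rangle-it\Sigma(\mu'')}d\mu''.$$
By (5.3),
$$\int h_z\bar\phi=t^{a/2}\int\chi_1\chi_2\chi_3\,\big(\mathcal A+O(1/t)\big)\frac{e^{it\sum c_jb_j}}{\prod_j\cosh(zb_j)}\,d\xi\,d\eta\,d\mu''.$$
Expand $1/\cosh(zb)=2\sum_{k\ge0}(-1)^ke^{-(2k+1)zb}$. The map $\mu''\mapsto(b_j)$ is a submersion near $\mu''_0$. By the Riemann–Lebesgue lemma, only the term with $2k_j+1=c_j$ for all $j$ survives as $t\to\infty$. Since the argument of $\mathcal A$ is almost constant on the support,
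$$\Big|\int h_z\bar\phi\Big|\gtrsim R^{a/2}.\tag{5.4}$$

**3.** By stationary phase and Lemma 6.2, the first integral in $\phi$ is $O(t^{-\frac12\binom a2})$. It decays rapidly in $t+|u'|$ when $u'/t^2$ is outside a small neighbourhood of $v_0$. The second integral decays rapidly in $t+|u''|$ when $u''/t$ is outside a small neighbourhood of $\nabla\Sigma(\mu_0'')$.

The function $\sum c_jb_j$ is convex, being a positive combination of Ky Fan norms. If $\omega$ is positive definite, so is the Hessian of $\Sigma$, and the second integral is $O(t^{-r/2})$.

If $\omega=0$, write $\mu''=g\cdot b$ in polar coordinates for the adjoint action, whose regular orbits have dimension $r$. Let $\mu_0''=g_0\cdot b^0$. Then $\nabla\Sigma(\mu_0'')=g_0\cdot c$, which is regular. For $u''/t$ near this point, the function $g\mapsto\langle g\cdot b,u''/t\rangle$ has exactly one critical point near $g_0$. It is non-degenerate, with critical value $\sum b_j\,b_j(u'')/t$. Stationary phase in $g$, followed by integration by parts in $b$, bounds the second integral by
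$$C_L\,t^{-r/2}\big(1+|b(u'')-tc|\big)^{-L}.$$
In both cases,
$$|\phi|\lesssim R^{-\frac12\binom a2-\frac r2}.\tag{5.5}$$

**4.** We now localize (5.4) in $x''$ and $u'''$. Since $\operatorname{Re}\coth(zb)\ge\tanh b$, formula (5.1) shows that inserting the characteristic function of $\{|x''|\le R^\varepsilon\}$ causes a negligible error.

Next insert $\zeta(u'''/R^{1+\varepsilon})$, where $\zeta\in C_c^\infty(V_W)$ equals $1$ near $0$. This replaces $\hat h_z(\cdot,M)$, where $M=\eta/t+\mu''$, by its average along $M+V_W$ against a Schwartz kernel at scale $R^{-1-\varepsilon}$. This kernel has integral $1$ and vanishing higher moments.

Every $\nu\in V_W$ equals $A^TM+MA$, where the only non-zero block of $A$ is $(\mu'')^{-1}\nu|_W:W\to W^\perp$. Hence the unit ball of $V_W$ lies in a bounded multiple of $B(\mu)$ whenever $|\mu-M|\le1/R$.

Given $k$, apply Lemma 3.1 with $h=h_{1/L}$ and $L=2k+4$, taking for $\Phi$ the function $y_+^{Lz-2}$ times a cutoff equal to $1$ on $[0,1]$. Then $K_\Phi=h_z$, and $\|\Phi\|_{H^j}\lesssim R^j$ for $j\le2k+1$. We obtain
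$$\|\partial_\nu^k\hat h_z(\cdot,\mu)\|_2\lesssim_kR^{k+1}\qquad(\nu\in V_W,\ |\nu|\le1,\ |\mu-M|\le1/R).$$
For all $\mu$ we also have $\|\hat h_z(\cdot,\mu)\|_2\lesssim1$. By Taylor's formula, the average differs from $\hat h_z(\cdot,M)$ by $O(R^{1-k\varepsilon})$ in $L^2$, for every $k$. As $x$ is now confined to a ball of radius $O(R)$, the second error is negligible too.

Finally, $\|h_z\|_2\lesssim1$, so we may discard the regions where $\phi$ decays rapidly. From (5.4) and (5.5) we conclude that
$$\int_{D_{W,t}}|h_{1+it}|\gtrsim R^\theta,\qquad\theta=\frac12\binom{a+1}2+\frac r2.\tag{5.6}$$
Here $D_{W,t}$ is defined by the following conditions:

- $(x'/t,u'/t^2)$ is close to $(\xi_0,v_0)$;
- $|x''|\le R^\varepsilon$ and $|u''|+|u'''|\lesssim R^{1+\varepsilon}$;
- $|b_1(u'')-c_1t|\le R^\varepsilon$, if $\omega=0$.

**5.** On $D_{W,t}$, the $n\times(n+1)$ matrix $(x/R,u/R^2)$ is within $O(R^{\varepsilon-1})$ of $(x'/R,u'/R^2)$. By Lemma 6.2, the latter has range $W$, and its non-zero singular values are $\asymp1$. So a point of $D_{W,t}$ determines $W$ up to $O(R^{\varepsilon-1})$. We can therefore choose $\asymp R^{(1-\varepsilon)\dim\mathcal W}$ elements $W\in\mathcal W$ for which the sets $\bigcup_tD_{W,t}$ are pairwise disjoint.

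If $\omega$ is positive definite, take the single frequency $t=R$. Then (5.2) and (5.6) give $\alpha\ge\dim\mathcal W+\theta$ as $\varepsilon\to0$.

If $\omega=0$, let $t$ run through the multiples of $\lceil3R^\varepsilon\rceil$ in $[R,2R]$, so that all the $D_{W,t}$ are disjoint. Choose the signs $\epsilon_t$ independently and uniformly at random. Pointwise,
$$\mathbb E\Big|\sum_t\epsilon_th_{1+it}\Big|\ge\max_t|h_{1+it}|,$$
while $\mathbb E\|\mathcal P\|_\infty\lesssim(R\log R)^{1/2}$ by the Salem–Zygmund inequality [K, Chapter 6]. Hence
$$R^{(1-\varepsilon)(\dim\mathcal W+1)+\theta}\lesssim R^{\alpha+\frac12+2\varepsilon},$$
and $\alpha\ge\dim\mathcal W+\theta+\frac12$. These are the two asserted bounds. ∎

**Theorem 5.2.** *Take $n\ge4$ and a sub-Laplacian $\mathcal L$ on $N_{n,2}$, so that $d=n(n+1)/2$. Let $q_n$ be the least $q$ attaining $\kappa_n$. Then the following hold:*

1. *if $\mathcal L$ is elliptic, then $\varsigma(\mathcal L)=(d+\kappa_n)/2$;*
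2. *in every case, $(d+\kappa_n-q_n+1)/2\le\varsigma(\mathcal L)\le(d+\kappa_n)/2$;*
3. *if $n\le7$, then $\varsigma(\mathcal L)=d/2+n-3$.*

*In addition, there is a $2$-step stratified group with $d=9$ and $\ell=5$ carrying a homogeneous sub-Laplacian of threshold $5$.*

*Proof.* The upper bounds follow from Theorem 4.3.

Write $\mathcal L=-\sum Y_j^2$. After an orthogonal change of the family $(Y_j)$, its first $n$ elements form a basis modulo $[\mathfrak g,\mathfrak g]$ and the others are central. By freeness, an automorphism reduces $\mathcal L$ to the form considered above, and $\omega$ is positive definite exactly when $\mathcal L$ is elliptic.

Since $\kappa_n>0$, both $q=q_n\ge1$ and $a=n-2q\ge2$. Apply Proposition 5.1 to the whole Grassmannian, which has dimension $2qa$. The identity
$$4qa+\binom{a+1}2+\binom{2q}2=d+2q(a-1)$$
proves 1 and 2. For $4\le n\le7$ we have $q_n=1$ and $\kappa_n=2(n-3)$, whence 3.

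Finally, let $V$ be the orthogonal complement in $\mathfrak{so}(4)$ of the standard symplectic matrix. Let $\mathcal W$ be the $3$-dimensional manifold of Lagrangian planes. If $W$ is Lagrangian, so is $W^\perp$, and both $\mathfrak{so}(W)$ and $\mathfrak{so}(W^\perp)$ lie in $V$. Proposition 5.1 with $\omega=0$ gives $\varsigma\ge3+\frac32+\frac12=5$, and Theorem 4.3 gives $\varsigma\le(9+1)/2$. ∎

## 6 Appendix: Technical Lemmas

**Lemma 6.1.** *For every ball $D$,*
$$\int_D|B(\mu)|^{-1}d\mu\lesssim(\log R)^n,$$
*with a constant depending only on $n$, $m$, $D$ and a bound for $\|J\|$.*

*Proof.* We use three standard facts (cf. [BCR]): semialgebraic selections exist, semialgebraic maps are $C^1$ off a null set, and the fibres of a semialgebraic family have boundedly many connected components.

Choose semialgebraically, for $M\in\mathfrak{so}(n)$, an orthogonal matrix $O$ such that $\Delta=O^TMO$ is block diagonal, with blocks $b_j\mathsf j$ and a zero block if $n$ is odd. Substitute $M=J_\mu$. For almost every $\mu$,
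$$O^TJ_\nu O=d\Delta(\nu)+[O^TdO(\nu),\Delta].$$
The $(j,k)$ entry of the commutator is $O\big((p_j+p_k)\|dO(\nu)\|\big)$. Consequently
$$\Gamma_\mu(\nu)\lesssim|d\Psi(\nu)|^2,\qquad\Psi:=\big(\mu,\ O,\ (\operatorname{arsinh}Rb_j)_j\big).$$
By the Cauchy–Binet formula, $|B(\mu)|^{-1}\asymp(\det\Gamma_\mu)^{1/2}$ is at most a constant times the sum of the absolute Jacobians of the maps formed by $m$ components of $\Psi$.

Each of these maps sends $D$ into a set of measure $O((\log R)^n)$. Since $\operatorname{arsinh}$ is injective, the regular preimages of a point are isolated points of a fibre of a fixed semialgebraic family, in which $J$ is a parameter. Their number is therefore bounded in terms of $n$ and $m$. The area formula completes the proof. ∎

**Lemma 6.2.** *Let $S(\xi,\eta)=\frac14\langle i\eta\cot(i\eta)\xi,\xi\rangle$ for $\xi\in\mathbb R^a$ and $\eta\in\mathfrak{so}(a)$ with $b_1(\eta)<\pi$. There is a point $(\xi_0,\eta_0)$ at which $\nabla_\eta^2S$ is negative definite, and such that $\xi_0$ and the range of $v_0=-\nabla_\eta S(\xi_0,\eta_0)$ span $\mathbb R^a$.*

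*Proof.* The matrices $T_k=(I-i\eta/k\pi)^{-1}$, $k\in\mathbb Z\setminus\{0\}$, are positive definite. The partial fraction expansion of the cotangent gives $i\eta\cot(i\eta)=I+\sum_{k\ne0}(I-T_k)$, the sum being taken symmetrically. Hence
$$\partial_\nu^2S=-\frac12\sum_{k\ne0}(k\pi)^{-2}\big|T_k^{1/2}\nu T_k\xi\big|^2 .$$
Choose $\eta$ with simple spectrum, and $\xi$ with a non-zero component along each eigenvector of $\eta$. By Cauchy's determinant, the vectors $T_k\xi$ span $\mathbb C^a$, so the Hessian is negative definite.

Near such a point, $(\xi,\eta)\mapsto(\xi,-\nabla_\eta S)$ is an open map. The spanning condition holds on a dense set of pairs $(\xi,v)$, because a generic $v\in\mathfrak{so}(a)$ has rank at least $a-1$. ∎
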